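\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\Areg}{\mathcal A^{\rm reg}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fD}{\mathfrak D}
\newcommand{\Br}{{\rm Br}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Monodromy of the Hitchin fibration for simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the monodromy group of the Hitchin fibration is arithmetic for every complex simple group, and we determine it exactly for $Spin(2n,\C)$ and the five exceptional groups. The answer is expressed through a quadratic form on the points of order two in the fibres.
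\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$ and $G$ a simply connected complex simple Lie group. The Hitchin map fibres the moduli space of $G$-Higgs bundles on $\Sigma$ over a vector space, and its general fibre is an abelian variety of dimension $N=(g-1)\dim G$ \cite{Hit87}. Parallel transport around the singular fibres gives a group $\Gamma$ of symplectic automorphisms of the period lattice $\Lambda$ of such a fibre. Our subject is the problem of identifying $\Gamma$.

For $SL(2,\C)$ the problem was studied by Copeland \cite{Cop05}, Schaposnik \cite{Sch13} and Baraglia and Schaposnik \cite{BS18}. Baraglia \cite{Bar18} solved it for $SL(n,\C)$ and $GL(n,\C)$ by constructing vanishing cycles on spectral curves and applying Janssen's theory of vanishing lattices \cite{Jan83}, which Beauville had used for hypersurfaces \cite{Bea86}. Outside type $A$ we know of no determination of $\Gamma$, nor of a proof that it has finite index in $Sp(\Lambda)$. We also use vanishing lattices, but we obtain their properties from the Artin braid group of $G$, without choosing a spectral curve.

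In Section \ref{sec:hit} we describe $\Lambda$ and its dual lattice $\Lambda^*\subset\Lambda\otimes\Q$. Section \ref{sec:van} shows that the vanishing cycles span $\Lambda\otimes\Q$, and generate $\Lambda$ outside type $C$. In Section \ref{sec:quad} we construct, in types $D$, $E$, $F$ and $G$, a monodromy invariant function $q:\Lambda\to\Z_2$ satisfying
\[
q(x+y)=q(x)+q(y)+\la x,y\ra .
\]
For $F_4$ there is a second such function $q'$, defined on $2\Lambda^*$ with the pairing $\frac12\la\,,\ra$. Section \ref{sec:mon} contains the main results.

\medskip
\noindent\textbf{Theorem \ref{thm:arith}.} \textit{For every simple group $G$, the group $\Gamma$ has finite index in $Sp(\Lambda)$. In types $B_n$ $(n\ge3)$, $D$, $E$, $F$ and $G$ it contains every $\phi\in Sp(\Lambda)$ with $(\phi-1)\Lambda^*\subset2\Lambda$.}

\medskip
\noindent\textbf{Theorem \ref{thm:main}.} \textit{In types $D$ and $E$, the group $\Gamma$ consists of all $\phi\in Sp(\Lambda)$ such that
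\[
\phi x-x\in\Lambda\quad\text{and}\quad q(\phi x-x)\equiv\la x,\phi x\ra \pmod 2\qquad\text{for all }x\in\Lambda^*.
\]
For $G_2$ it is the stabiliser of $q$ in $Sp(\Lambda)$, and for $F_4$ it is the stabiliser of $q$ and $q'$.}
\medskip

In types $D$ and $E$ we also compute the invariants of $(\Lambda,q)$:
\begin{itemize}
\item The group $\Lambda^*/\Lambda$ is $H^1(\Sigma,Z(G))$, and $q$ vanishes on the radical of $\Lambda/2\Lambda$.
\item The Arf invariant of $q$ is $1$ for $E_7$ in even genus, and $0$ in all other cases.
\end{itemize}
For example, the monodromy group for $E_8$ is the theta subgroup of $Sp(2N,\Z)$, of index $2^{N-1}(2^N+1)$, where $N=248(g-1)$. In types $B$ and $C$ we do not determine the index.

In Section \ref{sec:real} we deduce the orbits of $\Gamma$ on the points of order two, which are the real points of the fibres for the split real form.

\section{The Hitchin fibration}\label{sec:hit}

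We recall the cameral description of the fibres and translate it into homology with local coefficients. Type $A$ is covered by \cite{Bar18}, so from now on $G$ is not of type $A$. We count $D_3$ as $A_3$ and $B_2$ as $C_2$.

\subsection{Cameral covers}

Let $Q$ be the coroot lattice, of rank $n$, let $\ft=Q\otimes\C$, and let $W$ be the Weyl group. Normalise the invariant form $(\,,)$ so that short coroots have square $2$. For a root $\alpha$ put $\ell_\alpha=(\alpha^\vee,\alpha^\vee)/2$, so that $(\lambda,\alpha^\vee)=\ell_\alpha\,\alpha(\lambda)$. When there are two root lengths we write $r\in\{2,3\}$ for the larger value of $\ell_\alpha$. Outside type $C$ we have $\alpha(Q)=\Z$ for every root, and hence the coinvariants $Q_W$ vanish.

The quotient $\fc=\ft/W$ has homogeneous coordinates $p_1,\dots,p_n$, of degrees $d_1=2$ and $d_i\ge4$ for $i\ge2$. Let $D$ be the product of all the roots, $\fD\subset\fc$ its zero set and $\fc^\circ=\fc\setminus\fD$. The smooth locus $\fD^{\rm sm}$ is the image of the points lying on exactly one root hyperplane, and it has one component for each root length. Near the image of a point with dihedral stabiliser of order $2m$, the hypersurface $\fD$ is given by $v^2=u^m$, where $u,v$ are dihedral invariants of degrees $2,m$ and form part of a coordinate system. The braid group $\Br=\pi_1(\fc^\circ)$ is generated by meridians $\sigma_i$ lying over the simple reflections $s_i$, subject to the braid relations \cite{Bri71}.

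A subscript $K$ denotes the twist of a $\C^*$-space by the canonical bundle $K$ of $\Sigma$. The Hitchin map $h$ takes values in
\[
\A=H^0(\Sigma,\fc_K)=\bigoplus_i H^0(\Sigma,K^{d_i}).
\]
Let $\Areg$ be the set of $a$ for which $D(a)$ has only simple zeros, and let $U_a\subset\Sigma$ be the set where $D(a)\ne0$. The quotient map $\ft_K\to\fc_K$ is a $W$-cover over $\fc_K^\circ$. It defines a local system $\cQ$ with fibre $Q$, and we use the same symbol for its pullbacks.

\begin{proposition}\label{prop:W}
Suppose that the zeros of $D(a)$ are simple, apart from at most one double zero. Then the monodromy group of $\cQ$ on $U_a$ is $W$.
\end{proposition}

\begin{proof}
Choose a component of the $W$-cover of $U_a$, with group $W'$. Let $f$ be the product of the roots $\alpha$ with $s_\alpha\notin W'$, and $k$ their number. As $f$ is $W'$-invariant, it defines a holomorphic section of $K^k$ on $\Sigma$ which divides $D(a)$. Over a simple zero of $D(a)$ only one pair of roots vanishes on each local branch, and its reflection is the local monodromy, so it lies in $W'$. Thus $f$ has at most two zeros, counted with multiplicity. Since $k$ is even and $f$ has $k(2g-2)$ zeros, $k=0$.
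\end{proof}

\subsection{The period lattice}

Fix $a\in\Areg$ and write $U=U_a$, with inclusion $j:U\to\Sigma$. Define
\[
\Lambda={\rm im}\big(H^1_c(U,\cQ)\to H^1(U,\cQ\otimes\Q)\big)=H^1(\Sigma,j_*\cQ)/{\rm torsion}.
\]
The cup product and $(\,,)$ give a non-degenerate alternating integral form $\la\,,\ra$ on $\Lambda$. We identify $H^1_c(U,\cQ)$ with $H_1(U,\cQ)$, and $H^1(U,\cQ)$ with Borel--Moore homology. A \emph{boundary class} is a small loop about a puncture with a coefficient fixed by the local monodromy. Boundary classes generate the kernel of $H^1_c(U,\cQ)\to H^1(U,\cQ)$.

By \cite{DG02,DP12} the fibre $h^{-1}(a)$ is a torsor for the abelian variety $H^1(\Sigma,\mathcal T)$. Here $\mathcal T$ is the sheaf of $W$-equivariant holomorphic maps from the cameral curve $a^*\ft_K$ to the maximal torus. The exponential map to $\mathcal T$ has kernel $j_*\cQ$, and its cokernel is supported at the punctures, with stalks $\Z/\alpha(Q)$. It follows that $\Lambda=H_1(h^{-1}(a),\Z)$ outside type $C$, and that $\Lambda$ has finite index in this group in type $C$. These identifications hold in families, so the monodromy group of the Hitchin fibration is
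\[
\Gamma={\rm im}\big(\pi_1(\Areg,a)\to Sp(\Lambda)\big).
\]

\begin{proposition}\label{prop:dual}
Outside type $C$ we have $\Lambda^*=H^1(\Sigma,j_*\cQ^*)/{\rm torsion}$. In types $D$ and $E$ we have $\Lambda^*/\Lambda\simeq H^1(\Sigma,Z(G))$.
\end{proposition}

\begin{proof}
By Poincar\'e duality, $\Lambda^*$ consists of the classes in $H^1(U,\cQ^*)/{\rm torsion}$ whose restriction to a circle about each puncture is torsion. These restrictions lie in the groups $Q^*/\Z\alpha$, which are torsion free because $\alpha(Q)=\Z$. This proves the first claim.

In types $D$ and $E$ there is an exact sequence $0\to j_*\cQ\to j_*\cQ^*\to Q^*/Q\to0$, whose last term is the constant sheaf $Z(G)$. Surjectivity at the punctures again follows from $\alpha(Q)=\Z$. The torsion subgroup of $H^1(U,\cQ^*)$ is $(Q^*\otimes\Q/\Z)^W=0$, and $H^2(\Sigma,j_*\cQ)=Q_W=0$. The long exact sequence gives the second claim.
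\end{proof}

\begin{remark}\label{rem:dual}
For $G_2$ and $F_4$, the lattice $rQ^*\subset Q$ with the form $\frac1r(\,,)$ is again a coroot lattice of the same type, with the same Weyl group. Its short coroots are the long coroots of $Q$. By Proposition \ref{prop:dual}, its period lattice is $\Lambda'=r\Lambda^*\subset\Lambda$, with the form $\frac1r\la\,,\ra$. All that we prove for $\Lambda$ therefore applies to $\Lambda'$.
\end{remark}

\section{Vanishing cycles}\label{sec:van}

\subsection{The discriminant}

Write $a=(b,a')$, where $b\in H^0(\Sigma,K^2)$ and $a'$ is a section of $Y=\bigoplus_{i\ge2}K^{d_i}$. Since $(d_i-1)(2g-2)\ge6$ for $i\ge 2$, the restriction of $a'$ to any effective divisor of degree at most $5$ can be prescribed.

\begin{proposition}\label{prop:disc}
Away from a closed subset of codimension at least two in $\A$, every $a\notin\Areg$ is such that $D(a)$ has exactly one multiple zero $x_0$, which is double. Among these sections, those for which $a(x_0)$ lies on a given component of $\fD_K^{\rm sm}$ form an irreducible family.
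\end{proposition}

\begin{proof}
Fix $b\ne0$ and let $\fD_b\subset Y$ be the hypersurface $D(b(x),y)=0$. In a local trivialisation, the map $\C^*\times Y\to\fc$ given by $(t,x,y)\mapsto t\cdot(b(x),y)$ is a submersion except over the multiple zeros of $b$. Away from these, $\fD_b$ is therefore reduced, and has multiplicity at most two outside codimension three.

Jets of sections of $Y$ form an open subset of the jets of smooth curves in $Y$. For $k=2,3$, contact of order at least $k$ with such a hypersurface is a condition of codimension at least $k$ on these jets. This is clear at smooth points. At points of multiplicity two, contact of order three forces the tangent line into the tangent cone.

If $b$ has simple zeros, it follows that the $a'$ for which $D(a)$ has a triple zero or two multiple zeros have codimension at least two. For any $b\neq0$, a general $a'$ gives a point of $\Areg$: the same count applies where $b(x)\ne0$, and $D(0,a'(x))\neq0$ at the zeros of $b$ because $p_1$ does not divide $D$. Since $h^0(K^2)\ge3$, the $a\notin\Areg$ for which $b$ vanishes identically or has a multiple zero also have codimension at least two. We discard them, and the first claim follows.

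The pairs $(b,y)$, with $y\in\fD_b$ lying over a given component of $\fD_K^{\rm sm}$, form an open subset of an affine bundle over that component. Choosing a non-vertical tangent line to $\fD_b$ at $y$ gives an open subset of a projective bundle. Choosing $a'$ with this $1$-jet gives an affine bundle. The resulting variety is irreducible, which proves the second claim.
\end{proof}

We call a section as in the second claim a \emph{tangency}. For a nearby $a\in\Areg$ the double zero splits into two punctures with the same reflection $s_\alpha$, joined by a short arc $\gamma$. Put $\delta=\gamma\otimes\alpha^\vee$. If $c$ is a loop encircling $\gamma$, then with a suitable orientation
\begin{equation}\label{eq:loop}
c\otimes\lambda=\alpha(\lambda)\,\delta\qquad\text{in }H^1(U,\cQ\otimes\Q),
\end{equation}
as one sees by shrinking $c$ onto the two sides of $\gamma$. So $\delta\in\frac12\Lambda$, and $\delta\in\Lambda$ outside type $C$.

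The \emph{vanishing cycles} are the classes obtained by transporting $\pm\delta$ to the base point along paths in $\Areg$. They form a set $\Delta$, and we write $\Delta_\ell$ for the subset with $\ell_\alpha=\ell$. For $\delta\in\Delta_\ell$ and $x\in\Lambda$ the number $\la x,\delta\ra$ is divisible by $\ell$, and we put
\[
T_\delta(x)=x+\ell^{-1}\la x,\delta\ra\,\delta .
\]

\begin{proposition}\label{prop:PL}
The transvections $T_\delta$, $\delta\in\Delta$, generate $\Gamma$. Each $\Delta_\ell$ is a single $\Gamma$-orbit up to sign.
\end{proposition}

\begin{proof}
The group $\pi_1(\Areg)$ is generated by meridians about sections $a_0$ as in Proposition \ref{prop:disc}. Each acts by a diffeomorphism supported in a disc $B$ about $x_0$ which contains two punctures.

Suppose $a_0(x_0)$ is a singular point of $\fD_K$. Then the two reflections are distinct. Otherwise $a_0$ would lift to $\ft_K$ over $B$, and $D(a_0)$ would vanish to order at least four. So $j_*\cQ\otimes\Q$ has Euler characteristic $n-2$ on $B$, and its $H^0$ has dimension $n-2$. Hence its $H^1$ on $B$ vanishes. Every class in $\Lambda\otimes\Q$ can thus be supported outside $B$, and the meridian acts trivially.

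At a tangency we can move $a(x_0)$ transversally to $\fD_K$, so the meridian is the half twist along $\gamma$. On $B$ the system $\cQ\otimes\Q$ is the sum of the constant system $\ker\alpha$, which contributes nothing, and the sign system $\Q\alpha^\vee$. The half twist lifts to a Dehn twist on the double cover of $B$, whose core projects to $2\gamma$ with sign coefficients. A cycle crossing $\gamma$ once with coefficient $\lambda$ therefore changes by $\pm\alpha(\lambda)\delta$. Its intersection number with $\delta$ is $\ell_\alpha\alpha(\lambda)$, so the meridian acts by $T_\delta^{\pm1}$. Finally, the meridians of an irreducible hypersurface are conjugate, which gives the last claim.
\end{proof}

\subsection{Generating the lattice}

\begin{proposition}\label{prop:gen}
The set $\Delta$ spans $\Lambda\otimes\Q$. Outside type $C$ it generates $\Lambda$.
\end{proposition}

\begin{proof}
In type $C$ we tensor all coefficients with $\Q$, so that $Q_W=0$ in every case. Since $(T_\delta-1)\Lambda$ consists of multiples of $\delta$, it is enough to show that the coinvariants $\Lambda_\Gamma$ vanish. Let
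\[
\cU=\{(x,a)\in\Sigma\times\A \mid a(x)\in\fc_K^\circ\},
\]
and let $\cU^{\rm reg}$ be the part over $\Areg$, a fibre bundle with fibre $U$. By Proposition \ref{prop:W} we have $H_0(U,\cQ)=0$, so the Serre spectral sequence gives
\[
H_1(U,\cQ)_{\pi_1(\Areg)}\simeq H_1(\cU^{\rm reg},\cQ).
\]

Next, $H_1(\cU^{\rm reg},\cQ)\simeq H_1(\cU,\cQ)$. To see this, remove a closed subset of codimension two from $\A$, which does not change $\pi_1(\cU)$. We may then assume that $\A\setminus\Areg$ is a smooth hypersurface $S$ all of whose points satisfy the hypothesis of Proposition \ref{prop:W}. By the Thom isomorphism, $H_1(\cU,\cU^{\rm reg};\cQ)=0$ and $H_2(\cU,\cU^{\rm reg};\cQ)=H_0(\cU|_S,\cQ)=0$.

Each $K^{d_i}$ is globally generated, so evaluation makes $\cU$ an affine bundle over $\fc_K^\circ$. Thus $H_1(\cU,\cQ)=H_1(\fc_K^\circ,\cQ)$. This is a quotient of $H_1(\fc^\circ,\cQ)=H_1(\Br,Q)$, because $H_0(\fc^\circ,\cQ)=0$. A class in $H_1(\Br,Q)$ has the form $\sum\sigma_i\otimes\lambda_i$ with
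\[
\sum_i(1-s_i)\lambda_i=\sum_i\alpha_i(\lambda_i)\,\alpha_i^\vee=0 .
\]
The simple coroots are independent, so $s_i\lambda_i=\lambda_i$ for every $i$. Hence $H_1(\fc_K^\circ,\cQ)$ is generated by meridians of $\fD_K^{\rm sm}$ with invariant coefficients.

The section $a$ meets each component of $\fD_K^{\rm sm}$, since $\deg K>0$. Sliding along these components, we see that every such generator comes from a boundary class of $U$. So boundary classes generate $H_1(U,\cQ)_{\pi_1(\Areg)}$. They vanish in $\Lambda$, and therefore $\Lambda_\Gamma=0$.
\end{proof}

\subsection{A local model}

\begin{proposition}\label{prop:six}
Let $\alpha,\beta$ be adjacent simple roots. There are $x_1,x_3,x_5\in\Delta_{\ell_\alpha}$ and $x_2,x_4,x_6\in\Delta_{\ell_\beta}$ such that, for $x_i\in\Delta_\ell$,
\[
\la x_i,x_{i+1}\ra=\pm(\alpha^\vee,\beta^\vee),\qquad \la x_i,x_{i+2}\ra=\pm\ell,\qquad \la x_i,x_{k}\ra=0\quad(k>i+2).
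\]
\end{proposition}

\begin{proof}
Let $m\ge3$ be the order of $s_\alpha s_\beta$. Work near a general point of the corresponding stratum of $\fc$, where $\fD$ is $v^2=u^m$, and let $x$ be a coordinate centred at a general point of $\Sigma$.

We can prescribe the $2$-jet of $u(a(x))$ and the $4$-jet of $v(a(x))$ at $x=0$, with $a$ depending continuously on these jets. If $n\ge3$, then $p_1\ne0$ at our point. The Euler field is tangent to the stratum and transverse to the level set of $p_1$, so $(u,v)$ is a submersion on this level set, and it suffices to vary $a'$. If $n=2$, then $u$ is a multiple of $p_1$. In this case we also use that $H^0(\Sigma,K^2)$, having dimension at least three, surjects onto $2$-jets at a general point.

For a monic quartic polynomial $f$ and a small $\kappa>0$, choose $a$ in this way with
\[
u(a(x))=\kappa^{8/m}+O(x^3),\qquad v(a(x))=\kappa^4f(x/\kappa)+O(x^5).
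\]
Put $x=\kappa\xi$. Since $8/m<3$, the pair $(\kappa^{-8/m}u,\kappa^{-4}v)$ tends to $(1,f(\xi))$ as $\kappa\to0$, uniformly for bounded $\xi$ and $f$. Simple zeros persist under small perturbations. So does a simple tangency, after adjusting the constant term of $f$. A further small perturbation puts a path ending at a tangency in general position over the rest of $\Sigma$. Therefore the vanishing arcs of the family $(1,f(\xi))$ give elements of $\Delta$, and we may compute their intersection numbers in the $\xi$-plane.

The segment $u=1$, $-1\le v\le1$ is the image of an arc crossing a Weyl chamber from one wall to the other. So we may take the reflection to be $s_\alpha$ where $f=1$ and $s_\beta$ where $f=-1$. For $f=\xi^4$ the punctures are the points $\zeta^k$, where $\zeta=e^{\pi i/4}$. The local system is trivial on the open unit disc, and the reflections alternate between $s_\alpha$ and $s_\beta$. Let $x_i$ be the chord from $\zeta^{i-1}$ to $\zeta^{i+1}$, with the corresponding coroot as coefficient.

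These are vanishing cycles. Indeed, as $t$ increases from $0$ towards $1$, the roots of $\xi^4+t=1$ shrink radially and those of $\xi^4+t=-1$ move outwards. Once the former are close to $0$, we vary $f$ so as to bring two adjacent ones together along their chord. The other chords are treated by letting $t$ decrease towards $-1$.

The chords of $x_i$ and $x_{i+1}$ cross once. Those of $x_i$ and $x_{i+2}$ share one endpoint, and all other pairs are disjoint. The intersection numbers now follow from \eqref{eq:loop}, with $\lambda$ equal to half the coroot.
\end{proof}

\section{The quadratic form}\label{sec:quad}

In this section $G$ is of type $D$, $E$, $F$ or $G$. For $SL(n,\C)$ a quadratic form on the points of order two is provided by the mod $2$ index on the spectral curve \cite{Hit16,Bar18}. We shall use a double cover of $Q/2Q$ instead.

\subsection{Construction}

Suppose first that $G$ is simply laced, and identify roots with coroots. Put $V=Q/2Q$ and let $\hat V$ be the central extension of $V$ by $\{\pm1\}$ in which
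\[
\hat v^2=(-1)^{(v,v)/2},\qquad \hat u\hat v=(-1)^{(u,v)}\hat v\hat u .
\]
Here a hat denotes a lift. Let $\mathbb A$ be the real group algebra of $\hat V$, with the central element $-1$ identified with the scalar $-1$. Fix lifts of the simple roots and put
\[
\tilde\sigma_i=(1-\hat\alpha_i)/\sqrt2\in\mathbb A^\times .
\]
Conjugation by $\tilde\sigma_i$ fixes $\hat v$ if $(\alpha_i,v)$ is even, and sends it to $\hat v\hat\alpha_i$ otherwise. For adjacent $i,k$, conjugation by $\tilde\sigma_i\tilde\sigma_k$ therefore takes $\hat\alpha_i$ to $\hat\alpha_i\hat\alpha_k\hat\alpha_i=\hat\alpha_k$. So the braid relations hold. We obtain a homomorphism $\Br\to\mathbb A^\times$, written with a tilde, and an action of $\Br$ on $\hat V$ lifting its action on $V$. In type $A$ this is a well known representation of the braid group; see for instance \cite{FRW06}.

Let $z\in\Br$ be the full twist, that is, the class of a $\C^*$-orbit. Since $\tilde\sigma_i^2=-\hat\alpha_i$, the pure braid group maps into $\hat V$, and a meridian of the hyperplane $\alpha=0$ maps to a lift of $\alpha$. The loop $z$ links each hyperplane once, so $\tilde z$ is a lift of the sum $2\rho$ of the positive roots. Thus $\tilde z$ is central and
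\begin{equation}\label{eq:z}
\tilde z^{\,2}=(-1)^{(2\rho,2\rho)/2}.
\end{equation}
As $z$ acts trivially on $\hat V$, we get a $\C^*$-equivariant local system of groups on $\fc^\circ$. It gives a local system $\hat\cV$ on $\fc_K^\circ$, which is a central extension of $\cV=\cQ/2\cQ$.

For $F_4$ and $G_2$, regard $Q$ as the fixed lattice of a diagram automorphism of $E_6$ or $D_4$, of order $2$ or $3$ respectively. The simple coroots are the sums over the orbits of simple roots. The braid group maps to that of $E_6$ or $D_4$, each generator going to the product over an orbit and the full twist going to the full twist. We define $\hat V$ and $\hat\cV$ by restriction.

Let $\bar U$ be the complement in $\Sigma$ of small open discs about the punctures. The group
\[
H=H^1(\bar U,\partial\bar U;\cV)=H^1_c(U,\cQ)\otimes\Z_2
\]
classifies flat $\cV$-torsors with a flat section over each boundary circle. The second equality holds because $H^2_c(U,\cQ)=Q_W=0$. For $x\in H$, let
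\[
q(x)\in H^2(\bar U,\partial\bar U;\Z_2)=\Z_2
\]
be the obstruction to lifting these data to $\hat\cV$. If $x$ is given by a simplicial cocycle, then $q(x)$ is represented by $\hat x_{01}\hat x_{12}\hat x_{02}^{-1}$. Lifting $x+y$ by $\hat x\hat y$ and using the commutation rule, we find $q(x+y)=q(x)+q(y)+\la x,y\ra$. Since $\hat\cV$ is defined on all of $\cU$, the function $q$ is invariant under parallel transport over $\Areg$.

We shall need a formula for $q$. Trivialise $K$ smoothly away from one point of $U$. Standard generators of the fundamental group then have holonomies $A_i,B_i,M_1,\dots,M_k\in\Br$, where each $M_t$ is conjugate to some $\sigma_i$ and
\[
\prod_{i=1}^g[A_i,B_i]\prod_{t=1}^kM_t=z^{2g-2}.
\]
For a tuple $(a_i,b_i,v_t)\in V^{2g+k}$, consider the following element of $\hat V\subset\hat V\rtimes\Br$, which is independent of the lifts:
\begin{equation}\label{eq:w}
w=\prod_i[\hat a_iA_i,\hat b_iB_i]\ \prod_t\hat v_tM_t\hat v_t^{-1}\cdot z^{2-2g}.
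\end{equation}
The tuples with $w=\pm1$ describe the torsors with boundary sections, together with a trivialisation at the base point. Each $x\in H$ arises from exactly $|V|$ of them, and then $w=(-1)^{q(x)}$.

\subsection{The Arf invariant}

Let $R$ be the radical of $\la\,,\ra$ on $\Lambda/2\Lambda$. It equals $(\Lambda\cap2\Lambda^*)/2\Lambda$, and so is isomorphic to the $2$-torsion subgroup of $\Lambda^*/\Lambda$.

\begin{proposition}\label{prop:q}
The function $q$ descends to a $\Gamma$-invariant quadratic form on $\Lambda/2\Lambda$. In types $D$ and $E$ it vanishes on $R$, and its Arf invariant is
\[
\epsilon=(g-1)(2\rho,2\rho)/2 \pmod 2 .
\]
\end{proposition}

\begin{proof}
For $F_4$ and $G_2$ we have $(Q\otimes\Q/\Z)^W=0$, so $H^1(U,\cQ)$ is torsion free. The kernel of $H^1_c(U,\cQ)\to\Lambda$ is then generated by boundary classes, which pair to zero with everything. A boundary class corresponds to a tuple whose only non-zero entry $v_t$ is the reduction of some $\lambda\in Q$ fixed by $M_t$. After conjugation we may assume that $M_t$ is a generator. Then $\lambda$ is orthogonal to every simple root in the corresponding orbit, so $M_t$ fixes $\hat v_t$. By \eqref{eq:w}, $q$ vanishes on this class, and so $q$ descends.

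In types $D$ and $E$ we compute the Gauss sum of $q$, in the manner of Frobenius' count of homomorphisms from a surface group. Let $\tau:\mathbb A\to\mathbb R$ be the coefficient of $1$. Then
\[
|V|\sum_{x\in H}(-1)^{q(x)}=\tau\Big(\sum w\Big),
\]
where the last sum is over all tuples and we evaluate \eqref{eq:w} in $\mathbb A$.

Let $V_0$ be the radical of $V$, and put $P(y)=|V|^{-1}\sum_v\hat vy\hat v^{-1}$. This is the projection onto the centre of $\mathbb A$, which is spanned by the lifts of $V_0$. Checking on elements of $\hat V$, we find
\[
P(yy')=P(y'y),\qquad \sum_{a\in V}P(y\hat a^{-1})\,\hat a=|V_0|\,y .
\]
No root lies in $V_0$, so each puncture contributes the factor $|V|P(\tilde\sigma_i)=|V|/\sqrt2$ to $\sum w$. Each handle contributes
\[
\sum_{a,b}[\hat a\tilde A,\hat b\tilde B]=|V|\sum_aP(\tilde A^{-1}\hat a^{-1})\,\hat a\tilde A=|V|\,|V_0|.
\]
By \eqref{eq:z}, the Gauss sum is a positive multiple of $(-1)^\epsilon$. As it is non-zero, $q$ vanishes on the radical of $H$, which contains the kernel of $H\to\Lambda/2\Lambda$. So $q$ descends and vanishes on $R$. The sign of the Gauss sum gives the Arf invariant.
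\end{proof}

The number $(2\rho,2\rho)/2$ is $2\sum_{i<n}i^2$ for $D_n$, and is $156$, $399$, $1240$ for $E_6$, $E_7$, $E_8$. Thus $\epsilon=1$ exactly for $E_7$ in even genus.

\section{The monodromy groups}\label{sec:mon}

\subsection{Vanishing lattices}

Let $L$ be a lattice with a non-degenerate alternating integral form. For $E\subset L$ let $\Gamma_E$ be the group generated by the maps $x\mapsto x+\la x,\delta\ra\delta$ with $\delta\in E$. One calls $(L,E)$ a \emph{vanishing lattice} if $E$ generates $L$, is a single $\Gamma_E$-orbit, and contains two elements with pairing $1$. The \emph{graph} of a set of vectors in an alternating space over $\Z_2$ joins two vectors when their pairing is $1$. We use three known results.
\begin{itemize}
\item[(a)] If $(L,E)$ is a vanishing lattice, then $\Gamma_E$ contains every $\phi\in Sp(L)$ with $(\phi-1)L^*\subset2L$ \cite[Theorem 2.5]{Jan83}.
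\item[(b)] Suppose an alternating space over $\Z_2$ has a basis whose graph is connected and contains the $E_6$ diagram as an induced subgraph. Let $q$ be the quadratic refinement equal to $1$ on the basis. Then the group generated by the transvections in the basis vectors has two orbits outside the radical, distinguished by $q$ \cite{Jan83}, \cite[Theorem 6.2]{SSVZ00}.
\item[(c)] The orthogonal group of a quadratic form over $\Z_2$, with non-degenerate pairing and dimension at least six, is generated by the transvections in the vectors with $q=1$ \cite{Die71}.
\end{itemize}

Let $q:L\to\Z_2$ be a quadratic refinement of the form. For $\phi\in Sp(L)$ acting trivially on $L^*/L$, define
\[
c_\phi:L^*\to\Z_2,\qquad c_\phi(x)=q(\phi x-x)+\la x,\phi x\ra .
\]
Writing $S=\phi-1$, we have for $x,y\in L^*$
\begin{equation}\label{eq:S}
\la Sx,y\ra+\la x,Sy\ra+\la Sx,Sy\ra=0,
\end{equation}
and it follows that $c_\phi$ is additive. Direct expansion gives $c_{\phi\psi}(x)=c_\phi(\psi x)+c_\psi(x)$, and $c_\phi(x)=q(\phi x)+q(x)$ for $x\in L$. So the $\phi$ with $c_\phi=0$ form a group $\Theta(L,q)$, which preserves $q$. For $v\in L$,
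\begin{equation}\label{eq:c}
\phi(x)=x+\la x,v\ra v\quad\text{gives}\quad c_\phi(x)=(q(v)+1)\la x,v\ra .
\end{equation}

\begin{proposition}\label{prop:alg}
Let $(L,E)$ be a vanishing lattice, and suppose that $q$ equals $1$ on $E$ and vanishes on the radical $R$ of $\bar L=L/2L$. Suppose that the image $\bar E\subset\bar L$ contains six vectors whose graph is the $E_6$ diagram. Then $\Gamma_E=\Theta(L,q)$. This group induces the full orthogonal group of $\bar L/R$. Its orbits on $\bar L$ are the points of $R$ and the two level sets of $q$ in $\bar L\setminus R$.
\end{proposition}

\begin{proof}
By \eqref{eq:c} we have $\Gamma_E\subset\Theta(L,q)$. The six vectors are independent, since their Gram matrix is invertible. Suppose that an independent subset of $\bar E$ with connected graph spans a proper subspace. Some element of $\bar E$ lies outside this subspace and is not orthogonal to it, for otherwise the subspace would be $\Gamma_E$-invariant and would contain $\bar E$. Hence the six vectors extend to a basis in $\bar E$ with connected graph, and (b) gives the orbits. In particular, every $v\in\bar L$ with $q(v)=1$ lifts to $E$. Let $t_v\in\Gamma_E$ be the transvection in such a lift.

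Now let $\phi\in\Theta(L,q)$. We modify $\phi$ by elements of $\Gamma_E$ in three steps. First, by (c), the $t_v$ generate the orthogonal group of $\bar L/R$, so we may assume that $\phi$ acts trivially on $\bar L/R$.

Second, $\phi$ acts trivially on $R$, since it does so on $L^*/L$. Thus $\phi-1$ induces an element of ${\rm Hom}(\bar L/R,R)$. For $y\in R$ the product $t_vt_{v+y}$ acts on $\bar L$ by $x\mapsto x+\la x,v\ra y$. The vectors $v$ span $\bar L$, so we may assume that $\phi$ acts trivially on $\bar L$.

Third, let $S_\phi:L^*/2L^*\to\bar L$ be the reduction of $S=\phi-1$, viewed as an element of $\bar L\otimes\bar L$. Taking $x\in L$ in \eqref{eq:S} shows that $S_\phi$ has image in $R$. As $c_\phi=0$ and $q|_R=0$, the form $\la x,Sy\ra$ is alternating modulo $2$. So $S_\phi$ is a sum of tensors $y\otimes y'+y'\otimes y$ with $y,y'\in R$. The four vectors $v$, $v+y$, $v+y'$, $v+y+y'$ are mutually orthogonal in $\bar L$. The tensor of
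\[
t_v\,t_{v+y}\,t_{v+y'}\,t_{v+y+y'}
\]
is therefore the sum of their tensor squares, which is $y\otimes y'+y'\otimes y$. The map $\phi\mapsto S_\phi$ is additive on elements acting trivially on $\bar L$, so we may assume that $S_\phi=0$. Then $\phi\in\Gamma_E$ by (a).
\end{proof}

\subsection{Arithmeticity}

\begin{theorem}\label{thm:arith}
For every simple group $G$, the group $\Gamma$ has finite index in $Sp(\Lambda)$. In types $B_n$ $(n\ge3)$, $D$, $E$, $F$ and $G$, the pair $(\Lambda,\Delta_1)$ is a vanishing lattice, and $\Gamma$ contains every $\phi\in Sp(\Lambda)$ with $(\phi-1)\Lambda^*\subset2\Lambda$.
\end{theorem}

\begin{proof}
In type $A$ the first claim follows from \cite{Bar18} and (a), so we keep our standing assumption. Let $L\subset\frac12\Lambda$ be generated by $\Delta_1$. The form is integral on $L$. Outside type $C$ this holds because $L\subset\Lambda$. In type $C$ it follows from \eqref{eq:loop} with $\lambda=\alpha^\vee/2$, since any two short coroots have even inner product.

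If there are two root lengths, Proposition \ref{prop:six} gives $\delta\in\Delta_1$ and $\delta'\in\Delta_r$ with $\la\delta,\delta'\ra=r$. Then
\begin{equation}\label{eq:long}
T_{\delta'}(\delta)=\delta+\delta',
\end{equation}
so $\delta'\in L$, and $\Delta_r\subset L$ by Proposition \ref{prop:PL}. In all cases, Proposition \ref{prop:gen} now shows that $L$ spans $\Lambda\otimes\Q$, and that $L=\Lambda$ outside type $C$.

By Proposition \ref{prop:six} there are $\delta_1,\delta_2\in\Delta_1$ with $\la\delta_1,\delta_2\ra=1$. Their transvections generate $SL(2,\Z)$ on $\Z\delta_1+\Z\delta_2$. So the $\Gamma_{\Delta_1}$-orbit $O$ of $\delta_1$ contains every primitive vector of this plane. The subgroup $\Gamma_{\Delta_1}$ is normal in $\Gamma$, so $\Gamma$ permutes its orbits. Each $T_\delta$, $\delta\in\Delta$, fixes some primitive vector of the plane, and hence preserves $O$. Thus $O$ is stable under $\Gamma$ and under change of sign, and $O=\Delta_1$ by Proposition \ref{prop:PL}. So $(L,\Delta_1)$ is a vanishing lattice, and (a) completes the proof.
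\end{proof}

\subsection{Even spin groups and exceptional groups}

For $F_4$ let $q'$ be the quadratic form on $\Lambda'=2\Lambda^*$ given by Remark \ref{rem:dual} and Proposition \ref{prop:q}.

\begin{theorem}\label{thm:main}
In types $D$ and $E$ we have $\Gamma=\Theta(\Lambda,q)$. For $G_2$, the group $\Gamma$ is the stabiliser of $q$ in $Sp(\Lambda)$. For $F_4$, it is the stabiliser of $q$ and $q'$ in $Sp(\Lambda)$.
\end{theorem}

\begin{proof}
We first check the hypotheses of Proposition \ref{prop:alg} for $(\Lambda,\Delta_1)$. Each $\delta\in\Delta_1$ pairs to $1$ with some element of $\Lambda$, and $T_\delta$ preserves $q$. Hence $q(\delta)=1$.

In types $D$ and $E$ we have $q|_R=0$ by Proposition \ref{prop:q}. For $G_2$ we have $R=0$, since $3\Lambda^*\subset\Lambda$. For $F_4$ we have $R=\Lambda'/2\Lambda$, and $\Delta_2$ generates $\Lambda'$ by Theorem \ref{thm:arith} and Remark \ref{rem:dual}. Equation \eqref{eq:long} and the invariance of $q$ give $q=0$ on $\Delta_2$, so again $q|_R=0$.

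Apply Proposition \ref{prop:six} to two adjacent simple roots with short coroots or, for $G_2$, to the two simple roots. Modulo $2$, the pairing of $x_i$ and $x_k$ is $1$ exactly when $|i-k|\in\{1,2\}$. All the $x_i$ reduce to elements of $\bar\Delta_1$. For $G_2$ this is because $T_\delta T_{\delta'}(\delta)\equiv\delta'$ modulo $2$, with $\delta,\delta'$ as in \eqref{eq:long}. In $\Lambda/2\Lambda$ the vectors
\[
x_1+x_2,\quad x_1,\quad x_3,\quad x_5+x_6,\quad x_6
\]
lie in $\bar\Delta_1$ and form a chain. The vector $x_1+x_4+x_5+x_6$ is joined only to $x_3$. It also lies in $\bar\Delta_1$, being obtained from $x_4$ by the successive transvections in $x_3$, $x_1$, $x_5+x_6$ and $x_3$. These six vectors form an $E_6$ diagram.

Proposition \ref{prop:alg} gives $\Gamma_{\Delta_1}=\Theta(\Lambda,q)$, which proves the theorem in types $D$ and $E$. In the other two cases $\Gamma$ lies in the stated stabiliser. Let $\phi$ be any element of that stabiliser. We consider its action on $\Lambda^*/\Lambda\simeq\Lambda'/r\Lambda$, which is the quotient of $\Lambda'/r\Lambda'$ by its radical.

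For $G_2$ this is a symplectic space over $\Z_3$. By (a) applied to $\Lambda'$, the group $\Gamma$ contains the square of the transvection in every vector of $\Lambda'$. These squares generate the symplectic group over $\Z_3$, so we may assume that $\phi$ acts trivially on $\Lambda^*/\Lambda$. Since $\phi$ preserves $q$, the map $c_\phi$ factors through $\Lambda^*/\Lambda$. This group has odd order, so $c_\phi=0$ and $\phi\in\Gamma$.

For $F_4$, Proposition \ref{prop:alg} applied to $(\Lambda',\Delta_2)$ shows that $\Gamma$ induces the full orthogonal group of $q'$ on $\Lambda'/2\Lambda$. Again we may assume that $\phi$ acts trivially on $\Lambda^*/\Lambda$, and $c_\phi$ is a character of this group. Hence $c_\phi=\la\,\cdot\,,y\ra$ for some $y\in R$. For $\delta'\in\Delta_2$ we have $T_{\delta'}^2(x)=x+\la x,\delta'\ra\delta'$, whose character is $\la\,\cdot\,,\delta'\ra$ by \eqref{eq:c}. As $\Delta_2$ spans $R$, we can multiply $\phi$ by such squares to arrange that $c_\phi=0$. Thus $\phi\in\Gamma$.
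\end{proof}

\section{Real points and duality}\label{sec:real}

The Cartan involution $\theta$ of the split real form of $G$ defines an involution $(E,\Phi)\mapsto(\theta(E),-\theta(\Phi))$ of the moduli space. It preserves each non-singular fibre of $h$ and acts there as $x\mapsto-x$ about any fixed point \cite[Theorem 3]{BS16}. It also fixes the Hitchin section \cite{Hit92}. Over $\Areg$ its fixed point set is therefore the covering space associated with the action of $\Gamma$ on $\Lambda/2\Lambda$.

\begin{theorem}
Let $G$ be of type $D$ or $E$, and let $2^e$ be the order of the $2$-torsion subgroup of $Z(G)$. The fixed point set over $\Areg$ has $2^{2ge}+2$ connected components. Of these, $2^{2ge}$ are sections of $h$, and the other two have degrees
\[
2^{2N-1}+(-1)^\epsilon\,2^{N+ge-1}-2^{2ge}\qquad\text{and}\qquad 2^{2N-1}-(-1)^\epsilon\,2^{N+ge-1}.
\]
\end{theorem}

\begin{proof}
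The components correspond to the orbits listed in Proposition \ref{prop:alg}, and $|R|=2^{2ge}$ by Proposition \ref{prop:dual}. By Proposition \ref{prop:q}, the Gauss sum of $q$ on $\Lambda/2\Lambda$ is $(-1)^\epsilon2^{N+ge}$. This gives the sizes of the two level sets.
\end{proof}

The base $\A$ and the local system $\Lambda\otimes\Q$ depend only on the action of $W$ on $\ft$. So isogenous groups and Langlands dual groups have the same monodromy group, acting on commensurable lattices. In particular, types $B_n$ and $C_n$ pose a single remaining problem. For $n\ge3$, Theorem \ref{thm:arith} reduces it to finding the image of $\Gamma$ in the automorphism group of the finite group $\Lambda^*/2\Lambda$ attached to $Spin(2n+1,\C)$.

\begin{thebibliography}{SSVZ00}

\bibitem[Bar18]{Bar18} D. Baraglia, Monodromy of the $SL(n)$ and $GL(n)$ Hitchin fibrations. \emph{Math. Ann.} \textbf{370} (2018), 1681--1716.

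\bibitem[BS16]{BS16} D. Baraglia, L. P. Schaposnik, Real structures on moduli spaces of Higgs bundles. \emph{Adv. Theor. Math. Phys.} \textbf{20} (2016), 525--551.

\bibitem[BS18]{BS18} D. Baraglia, L. P. Schaposnik, Monodromy of rank 2 twisted Hitchin systems and real character varieties. \emph{Trans. Amer. Math. Soc.} \textbf{370} (2018), 5491--5534.

\bibitem[Bea86]{Bea86} A. Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes. Lecture Notes in Math. \textbf{1194}, Springer (1986), 8--18.

\bibitem[Bri71]{Bri71} E. Brieskorn, Die Fundamentalgruppe des Raumes der regul\"aren Orbits einer endlichen komplexen Spiegelungsgruppe. \emph{Invent. Math.} \textbf{12} (1971), 57--61.

\bibitem[Cop05]{Cop05} D. J. Copeland, Monodromy of the Hitchin map over hyperelliptic curves. \emph{Int. Math. Res. Not.} (2005), no. 29, 1743--1785.

\bibitem[Die71]{Die71} J. Dieudonn\'e, \emph{La g\'eom\'etrie des groupes classiques}, 3rd edition. Springer (1971).

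\bibitem[DG02]{DG02} R. Donagi, D. Gaitsgory, The gerbe of Higgs bundles. \emph{Transform. Groups} \textbf{7} (2002), 109--153.

\bibitem[DP12]{DP12} R. Donagi, T. Pantev, Langlands duality for Hitchin systems. \emph{Invent. Math.} \textbf{189} (2012), 653--735.

\bibitem[FRW06]{FRW06} J. Franko, E. Rowell, Z. Wang, Extraspecial 2-groups and images of braid group representations. \emph{J. Knot Theory Ramifications} \textbf{15} (2006), 413--427.

\bibitem[Hit87]{Hit87} N. J. Hitchin, Stable bundles and integrable systems. \emph{Duke Math. J.} \textbf{54} (1987), 91--114.

\bibitem[Hit92]{Hit92} N. J. Hitchin, Lie groups and Teichm\"uller space. \emph{Topology} \textbf{31} (1992), 449--473.

\bibitem[Hit16]{Hit16} N. J. Hitchin, Higgs bundles and characteristic classes. \emph{Arbeitstagung Bonn 2013}, Progr. Math. \textbf{319}, Birkh\"auser (2016), 247--264.

\bibitem[Jan83]{Jan83} W. A. M. Janssen, Skew-symmetric vanishing lattices and their monodromy groups. \emph{Math. Ann.} \textbf{266} (1983), 115--133.

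\bibitem[Sch13]{Sch13} L. P. Schaposnik, Monodromy of the $SL_2$ Hitchin fibration. \emph{Internat. J. Math.} \textbf{24} (2013), 1350013.

\bibitem[SSVZ00]{SSVZ00} B. Shapiro, M. Shapiro, A. Vainshtein, A. Zelevinsky, Simply-laced Coxeter groups and groups generated by symplectic transvections. \emph{Michigan Math. J.} \textbf{48} (2000), 531--551.

\end{thebibliography}

\end{document}
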